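\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assertion}[theorem]{Assertion}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}

\title{CMC foliations under a lower Ricci bound,\\ and their singularities in Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every CMC foliation of a complete manifold with non-negative Ricci curvature is minimal. More generally, on a complete $(n+1)$-manifold with $\Ric\geq -nK$ the mean curvatures of the leaves satisfy $|H|\leq \frac12\sqrt{(n+4)K}$, and there is a corresponding interior estimate in any geodesic ball. We then classify, in every dimension, the non-minimal leaves of CMC foliations of $\R^{n+1}$ with a closed singular set which is countable or, more generally, has packing dimension less than one. These leaves are round spheres, and they form at most two nested families.
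\end{abstract}

\section{Introduction.}

This paper deals with smooth codimension-one foliations $\cF$ of a Riemannian manifold $X$ of dimension $n+1$ in which each leaf has constant mean curvature, the constant being allowed to depend on the leaf. As in Meeks and P\'erez~\cite{mp}, we call these \emph{CMC foliations}. We write $H$ for the average of the principal curvatures of the leaves. The function $|H|$ is defined on $X$ even if $\cF$ is not transversely orientable. Leaves are not assumed to be proper.

Our first theorem says that a lower bound for the Ricci curvature controls $H$. No information on the sectional curvature, the volume or the injectivity radius is needed.

\begin{theorem}[Mean Curvature Estimate for CMC Foliations]\label{main}
For $n\geq 1$ and $\lambda>\frac12\sqrt{n+4}$ there exists $C=C(n,\lambda)$ with the following property. Let $\cF$ be a CMC foliation of a Riemannian $(n+1)$-manifold $X$. Suppose that the ball $B(p,\rho)$ has compact closure in $X$ and that $\Ric\geq -nK$ on it, where $K\geq 0$. Then
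\[
|H(p)|\leq \max\{\lambda\sqrt K,\ C/\rho\}.
\]
\end{theorem}

Letting $\rho\to\infty$, and then $\lambda\to\frac12\sqrt{n+4}$, we obtain a global statement.

\begin{corollary}\label{cor}
If $X$ is complete and $\Ric\geq -nK$, then every CMC foliation of $X$ satisfies $|H|\leq\frac12\sqrt{(n+4)K}$. In particular, every CMC foliation of a complete manifold with non-negative Ricci curvature is minimal.
\end{corollary}

Meeks and P\'erez~\cite{mp} showed that when the metric on a closed manifold can be chosen freely, the Euler characteristic is the only obstruction to a non-minimal CMC foliation. Their structure theorem also shows how a given metric constrains such a foliation. The maximum of $|H|$ is attained on a compact stable leaf, and so $\Ric\geq -nK$ forces $|H|\leq\sqrt K$. For $K=0$ this goes back to Barbosa, Kenmotsu and Oshikiri~\cite{bko}.

On a non-compact manifold there need be no extremal leaf. Meeks~\cite{me} proved that CMC foliations of $\R^3$ consist of planes. Meeks, P\'erez and Ros~\cite{mpr1} conjectured that CMC foliations of $\R^{n+1}$ are minimal, and that $|H|$ is bounded by a dimensional constant when the absolute sectional curvature is at most one. They obtained such results in ambient dimensions at most five. Both conjectures were recently proved by Sampaio and da Silva~\cite{ss2,ss3}, who showed that $|H|\leq (n+1)\sqrt K$ on complete manifolds with \emph{sectional} curvature at least $-K$. Their argument uses the Hessian comparison theorem, which is not available under a Ricci bound. In~\cite{ss1} they had conjectured that $\Ric\geq -nK$ should imply $|H|\leq \sqrt K$ on any complete manifold. Corollary~\ref{cor} proves this conjecture for $K=0$ and gives a universal bound for $K>0$.

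The proof of Theorem~\ref{main} combines two classical ideas. The first is that the unit normal of a foliation acts as a calibration, as in Sullivan~\cite{su} and Solomon~\cite{so}. The second is the comparison of Heintze and Karcher~\cite{hk}, which underlies the proof of Alexandrov's theorem by Montiel and Ros~\cite{mr}. On the mean convex side of a leaf with almost maximal mean curvature, we compare the normal of the foliation with the normal of the parallel hypersurfaces. The two fields agree on the leaf, but the divergence of the second soon exceeds that of the first. We show that this forces the area of the leaf to grow faster than the ambient volume permits. The comparison takes the place of the stability inequality, and our constant is the one suggested by the bound of Brooks~\cite{br} for the bottom of the spectrum. One-sided normal neighborhoods were used for a related purpose by Niu~\cite{niu}, in his work on properly embedded hypersurfaces of finite index in $\R^{n+1}$.

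The paper is arranged as follows. Section~\ref{sec2} introduces calibrated domains and collects their basic properties. Section~\ref{sec3} contains the comparison just described, and Section~\ref{sec4} deduces Theorem~\ref{main} from it.

In Section~\ref{sec5} we apply the same comparison to foliations with singularities. Meeks, P\'erez and Ros~\cite{mpr2} proved that the leaves of a CMC foliation of $\R^3$ minus a closed countable set lie in spheres and planes. Their proof depends on curvature estimates for the leaves. Such estimates fail in high dimensions, because of the entire minimal graphs of~\cite{bdg}. We show that the classification of the non-minimal leaves nevertheless holds in every dimension, and for a larger class of singular sets. To state the result, we fix some notation.
\begin{itemize}
\item $n\geq2$, and $U$ is either $\R^{n+1}$ or an open ball in $\R^{n+1}$.
\item A relatively closed set $S\subset U$ is \emph{small} if it is totally disconnected and is covered by countably many compact sets of upper Minkowski dimension less than $n-1$.
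\end{itemize}
Closed countable sets are small, and so are all closed sets of packing dimension less than one.

\begin{theorem}[Classification Theorem for Singular CMC Foliations]\label{main2}
Let $S\subset U$ be small and let $\cF$ be a CMC foliation of $U-S$. Then:
\begin{enumerate}
\item There is a constant $C$, depending only on $n$, such that if $B(y,\rho)\subset U$, $y\notin S$ and $|H(y)|>C/\rho$, then the leaf through $y$ is the complement of $S$ in a round sphere.
\item If $U=\R^{n+1}$, every non-minimal leaf is the complement of $S$ in a round sphere. The set $\{H\neq0\}$ has at most two components. Each has the form $\Pi-S$, where $\Pi$ is $\R^{n+1}$ or an open half-space, and its leaves bound nested balls.
\item If $U=\R^{n+1}$ and $\cF$ is not minimal, then every minimal leaf that is properly embedded in $\R^{n+1}-S$ is the complement of $S$ in a hyperplane.
\end{enumerate}
\end{theorem}

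\begin{remark}
\begin{enumerate}[(i)]
\item Concentric spheres realize the case $\Pi=\R^{n+1}$. The spheres tangent to a hyperplane at a fixed point, together with that hyperplane, realize the case of two half-spaces.
\item Coaxial cylinders foliate the complement of a line. So ``packing dimension less than one'' cannot be relaxed to ``at most one'', in any dimension.
\item For uncountable $S$, the theorem goes beyond~\cite{mpr2} even in $\R^3$. On the other hand, \cite{mpr2} also treats weak foliations and non-proper minimal leaves, which we do not classify.
\item We do not claim that the constant in Corollary~\ref{cor} is optimal for $K>0$.
\end{enumerate}
\end{remark}

\section{Preliminaries.}\label{sec2}

We write $|E|$ for volume, $P(E;\cdot)$ for perimeter and $\cH^k$ for Hausdorff measure. If $N$ is a unit normal field of $\cF$, we set
\[
h=\Div N,\qquad\text{so that}\quad |h|=n|H|.
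\]
From now on, the mean curvature of the boundary $\Sigma$ of a domain means $\Div_\Sigma\nu$, with $\nu$ the outer unit normal. Thus the boundary of a Euclidean ball of radius $r$ has mean curvature $n/r$.

A relatively closed subset $S$ of an open set of $\R^{n+1}$, $n\geq2$, is \emph{negligible} if $\cH^{n-1}(S)=0$. Small sets are negligible. Negligible sets have the following standard properties.
\begin{enumerate}[(N1)]
\item $S$ does not disconnect any connected open set or any connected smooth hypersurface. The complement of $S$ in a convex open set is simply connected.
\item For each compact set $Q$ there are Lipschitz functions $0\leq\zeta_j\leq1$, vanishing near $S\cap Q$ and tending to $1$ pointwise off $S$, with $\int|\nabla\zeta_j|\to0$. Moreover $\int_\Sigma|\nabla \zeta_j|\to0$ for any hypersurface $\Sigma$ whose area in balls of radius $r$ centered in $Q$ is $O(r^n)$.
\end{enumerate}
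Both parts of (N1) follow from general position. For (N2), cover $S\cap Q$ by finitely many balls with $\sum r_i^{n-1}<1/j$ and take the minimum of the usual cut-off functions.

\begin{definition}\label{defreg}
Let $\cF$ be a CMC foliation of a simply connected manifold $Y$, and fix a unit normal field $N$. A leaf is \emph{regular} if the value of $h$ on it is a regular value of $h\colon Y\to\R$.

A regular leaf is a component of a regular level set of $h$, so it is properly embedded. A properly embedded leaf $L$ separates $Y$ into two components, and we let $\Omega(L)$ be the one out of which $N$ points. When $Y=U-S$ with $S$ negligible, we replace this component by the interior of its closure in $U$. By (N1), the boundary of $\Omega(L)$ in $U$ is then $\overline L$.
\end{definition}

\begin{definition}\label{defcal}
Let $B$ be an open ball in a Riemannian $(n+1)$-manifold. Let $S\subset B$ be either empty or, if $B$ is Euclidean, negligible. An open set $\Omega\subset B$, with boundary $\partial\Omega$ relative to $B$, is \emph{$(c,\Lambda)$-calibrated} by $Z$ if:
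\begin{enumerate}
\item $Z$ is a locally Lipschitz vector field on $B-S$ with $|Z|\leq1$ and $|\Div Z|\leq\Lambda$ almost everywhere.
\item $\Sigma=\partial\Omega-S$ is a smooth hypersurface, dense in $\partial \Omega$, with $\Omega$ lying on one side of it. Its outer unit normal is $Z$ and its mean curvature is the constant $c$.
\end{enumerate}
\end{definition}

Recall that a set $\Omega$ of locally finite perimeter in a Euclidean ball $B$ is a \emph{$\Lambda$-minimizer} if $P(\Omega;B')\leq P(E;B')+\Lambda|\Omega\triangle E|$ whenever $\Omega\triangle E\Subset B'\Subset B$. Its boundary is understood to be the support of its perimeter. A boundary point is \emph{regular} if the boundary is a $C^{1,\alpha}$ hypersurface near it. We use the following classical facts, see~\cite{gi} and Part III of~\cite{ma}.
\begin{enumerate}[(M1)]
\item A non-trivial perimeter minimizing cone whose boundary lies in a half-space is itself a half-space. Consequently, a boundary point of a $\Lambda$-minimizer is regular if it lies on the boundary of an open ball that misses $\partial\Omega$. Likewise, if the boundary of a perimeter minimizer in $\R^{n+1}$ is non-empty and lies in a half-space, then it is a hyperplane.
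\item A sequence of $\Lambda$-minimizers has a subsequence converging in $L^1_{\rm loc}$ to a $\Lambda$-minimizer. The boundaries converge locally in the Hausdorff sense. Near each regular point of the limit they converge as single $C^{1,\alpha}$ graphs.
\end{enumerate}

\begin{lemma}\label{lemcal}
Let $\Omega\subset B$ be $(c,\Lambda)$-calibrated by $Z$.
\begin{enumerate}
\item The perimeter measure of $\Omega$ is the area measure of $\Sigma$. For every Lipschitz function $f$ with compact support in $B$,
\begin{equation}\label{eqdiv}
\int_\Sigma f=\int_\Omega\Div(fZ)=-\int_{B-\Omega}\Div(fZ).
\end{equation}
\item If $B$ is Euclidean and $B(y,2r)\Subset B$, then $\cH^n(\Sigma\cap B(y,r))\leq(\Lambda+1/r)|B(y,2r)|$. Moreover, for every vector field $W\in C^1_c(B)$,
\begin{equation}\label{eqvar}
\int_\Sigma\Div_\Sigma W=c\int_\Sigma\langle W,Z\rangle .
\end{equation}
\item If $B$ is Euclidean, then $\Omega$ is a $\Lambda$-minimizer. Near each of its regular points, including those in $S$, $\partial\Omega$ is smooth with mean curvature $c$.
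\end{enumerate}
\end{lemma}

\begin{proof}
For item 1 we may assume $f\geq0$. Apply the divergence theorem to $f\zeta_jZ$ on each side of $\Sigma$. The volume integrals converge, because $Z$ and $\Div Z$ are bounded. Fatou's lemma shows that $\Sigma$ has locally finite area, and dominated convergence gives \eqref{eqdiv}. The same argument with an arbitrary smooth field in place of $fZ$ identifies the perimeter measure.

The area bound in item 2 is \eqref{eqdiv} for a cut-off function. Formula \eqref{eqvar} holds for $\zeta_jW$, and it passes to the limit by (N2).

For item 3, let $\Omega\triangle E\Subset B'\Subset B$, and choose $f\geq0$ equal to $1$ on $B'$. The Gauss--Green formula for $f\zeta_jZ$ on $E$ gives, in the limit, $\int_E\Div(fZ)\leq\int_{\partial^*E}f$. Comparing with \eqref{eqdiv} we get $P(\Omega;B')-P(E;B')\leq\Lambda|\Omega\triangle E|$. Near a regular point, \eqref{eqvar} says that the graph is a weak solution of the constant mean curvature equation, so it is smooth.
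\end{proof}

The next lemma is De Giorgi's density estimate, in a form that allows collapsing. Suppose that $B(x,10)$ has compact closure and $\Ric\geq-n$ on it, and put $B_1=B(x,1)$. Then every set $E$ of finite perimeter satisfies
\begin{equation}\label{eqiso}
\min\{|E\cap B_1|,|B_1-E|\}^{\frac n{n+1}}\,|B_1|^{\frac1{n+1}}\leq C_0\,P(E;B_1),\qquad C_0=C_0(n).
\end{equation}
This is the local Sobolev--Poincar\'e inequality of Maheux and Saloff-Coste~\cite{msc}. It also follows from Buser's Poincar\'e inequality~\cite{bu} and volume comparison, by the results of~\cite{hak}.

\begin{lemma}\label{lemdens}
In this situation, let $\Omega\subset B(x,10)$ be $(c,3n+3)$-calibrated, with $x\in\partial\Omega$. Then $\cH^n(\Sigma\cap B_1)\geq\theta|B_1|$ for some $\theta=\theta(n)>0$.
\end{lemma}

\begin{proof}
Put $\Lambda=3n+3$. Let $E$ be $\Omega$ or its complement, and let $V(r)=|E\cap B(x,r)|$, which is positive for $r>0$. By \eqref{eqdiv}, $\cH^n(\Sigma\cap B(x,r))\leq V'+\Lambda V$ for almost every $r<1$. Hence $E\cap B(x,r)$ has perimeter at most $2V'+\Lambda V$.

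Suppose that $V(1)\leq\min\{\frac12,(2C_0\Lambda)^{-n-1}\}|B_1|$. Then the term $\Lambda V$ can be absorbed in \eqref{eqiso}, which yields $V^{\frac n{n+1}}|B_1|^{\frac1{n+1}}\leq4C_0V'$. Integrating, $V(1)\geq(4(n+1)C_0)^{-n-1}|B_1|$.

In either case, both $\Omega$ and its complement fill a definite fraction of $B_1$. Now apply \eqref{eqiso} to $\Omega$.
\end{proof}

We will twice use a familiar selection argument.

\begin{lemma}\label{lempick}
Let $F$ be a subset of a metric space, $p\in F$ and $\sigma,R,\rho>0$. Let $u\colon F\to[0,\infty)$ be bounded on $F\cap B(p,\rho)$, with $u(p)\rho>R(1+1/\sigma)$. Then there is $y\in F$ such that $u(y)\geq u(p)$, $B(y,R/u(y))\subset B(p,\rho)$, and $u\leq(1+\sigma)u(y)$ on $F\cap B(y,R/u(y))$.
\end{lemma}

\begin{proof}
Start with $y_0=p$. If $y_j$ fails the last condition, pick $y_{j+1}\in F\cap B(y_j,R/u(y_j))$ with $u(y_{j+1})>(1+\sigma)u(y_j)$. Since $\sum R/u(y_j)<\rho$, all these balls lie in $B(p,\rho)$. The process stops because $u$ is bounded there.
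\end{proof}

\section{A comparison theorem for calibrated domains.}\label{sec3}

Both of our theorems rest on the following proposition. It says that the divergence of a calibration must exceed the mean curvature of the boundary by a definite amount, somewhere on the mean convex side.

\begin{proposition}\label{key}
Let $0\leq\kappa<\frac4{n+4}$. There exist $\eta\in(0,\frac12)$ and $R\geq10$, depending only on $n$ and $\kappa$, such that $n-\eta>n\sqrt\kappa$ and the following holds. Let $B=B(x,R)$ have compact closure and satisfy $\Ric\geq-n\kappa$. Let $\Omega\subset B$ be $(c,3n+3)$-calibrated by $Z$, with $x\in\partial\Omega$ and $c\geq n-\eta$. Then $\Div Z>n+\eta$ on a subset of $\Omega$ of positive volume.
\end{proposition}

Note that the statement remains true if $\eta$ is decreased or $R$ is increased.

\begin{proof}
The hypothesis on $\kappa$ says that $n^2\kappa<4n(1-\kappa)$. So we can fix $\beta$ and $q$ with
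\[
\beta>n\sqrt\kappa,\qquad \beta^2/4<q<n(1-\kappa).
\]
For $a>0$ and $s\in[0,1]$, define
\[
\chi(s)=\Big(\frac1{s+a}-\frac1{1+a}\Big)^2,\qquad
w(s)=\chi(s)\Big(qs-\frac{\beta^2}4(s+a)\Big),
\]
and extend $\chi$ by zero for $s>1$. Since $\chi/|\chi'|\leq(s+a)/2$ on $[0,1)$, we have there
\begin{equation}\label{eqw}
qs\chi-\frac{\beta^2\chi^2}{2|\chi'|}\geq w .
\end{equation}
As $a\to0$, $\int_0^1s\chi\to\infty$ while $a\int_0^1\chi\leq1$. We fix $a$ so that
\[
I:=\int_0^1w(s)\,ds>0 .
\]
Below, $C$ denotes constants depending only on $n,\beta,q,a$. We will choose a small $\delta\in(0,\frac12)$, then $\eta$ with
\begin{equation}\label{eqeta}
\eta\leq\delta^2,\qquad (n-\eta)^2/n-n\kappa\geq q,
\end{equation}
and finally $R$. Observe that \eqref{eqeta} implies $n-\eta>n\sqrt\kappa$.

Arguing by contradiction, assume that $\Div Z\leq n+\eta$ almost everywhere in $\Omega$. Let $d=\dist(\cdot,B-\Omega)$, and put $\nu=-\nabla d$ in $\Omega$.

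\begin{assertion}\label{ass1}
Let $f\geq0$ be a Lipschitz function on $B$ that vanishes outside $B(x,R-2)$ and on $\{d\geq\delta\}$. Then
\begin{equation}\label{eqtwo}
\int_\Omega\big[(n-\eta+qd)f+\langle\nabla f,\nu\rangle\big]\ \leq\ \int_\Sigma f\ \leq\ \int_\Omega\big[(n+\eta)f+\langle\nabla f,Z\rangle\big].
\end{equation}
\end{assertion}

\begin{proof}
The second inequality follows from \eqref{eqdiv}.

For the first, note that each point of $\Omega$ where $f>0$ has a nearest point $y$ in $\partial\Omega\cap B(x,R-1)$. Near $y$ the boundary is smooth with mean curvature $c$; when $S\neq\emptyset$, this follows from (M1) and Lemma~\ref{lemcal}. Therefore, up to a null set, $\Omega\cap\{f>0\}$ is covered exactly once by the inner normal geodesics issuing from the smooth points $y$ of $\partial \Omega$. Here each geodesic is followed for $0<t<\tau(y)$, where $\tau(y)\leq\delta$ is the last time in $[0,\delta]$ at which $d=t$. Along these geodesics $\partial_t=-\nu$.

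Let $J(y,t)$ be the Jacobian of this parameterization, and let $k=-\partial_t\log J$. The Riccati equation gives
\[
k'\geq k^2/n-n\kappa,\qquad k(0)=c\geq n-\eta .
\]
By \eqref{eqeta}, $k\geq n-\eta+qt$. Hence
\[
\int_0^{\tau(y)}\big[(n-\eta+qt)f-\partial_tf\big]J\,dt\leq-\int_0^{\tau(y)}\partial_t(fJ)\,dt\leq f(y).
\]
Integrating in $y$ and using $\cH^n(S)=0$, we obtain the first inequality.
\end{proof}

Let $r=\dist(x,\cdot)$ and consider the weight
\[
\psi=\big(e^{-\beta r}-e^{-\beta(R-2)}\big)_+,\qquad |\nabla\psi|\leq\beta\psi+\ve,\qquad \ve:=\beta e^{-\beta(R-2)}.
\]
We introduce the quantities
\[
A=\int_\Sigma\psi,\qquad m(t)=\int_{\{d=t\}}\psi\,d\cH^n,\qquad \cE=\ve|B| .
\]

\begin{assertion}\label{ass2}
If $2(n+1+\beta)\delta\leq1$, then $|m(t)-A|\leq C(\delta A+\cE)$ for almost every $t\in(0,\delta)$.
\end{assertion}

\begin{proof}
Put $V=\int_0^\delta m$. Take $f=\psi\,g(d)$ in \eqref{eqtwo}, where $g$ is Lipschitz and non-increasing, $g(0)=1$, and $g=0$ on $[\delta,\infty)$. In $\Omega$ we have
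\begin{equation}\label{eqgrad}
\nabla f=g\nabla\psi+\psi|g'|\,\nu .
\end{equation}
By the coarea formula, the two inequalities in \eqref{eqtwo} give
\[
\int_0^\delta|g'|m\leq A+\beta V+\cE,\qquad A\leq\int_0^\delta|g'|m+(n+1+\beta)V+\cE .
\]
As $|g'|$ is an arbitrary bounded probability density on $(0,\delta)$, it follows that $|m-A|\leq(n+1+\beta)V+\cE$ almost everywhere. Integrating this over $(0,\delta)$ gives $V\leq2\delta(A+\cE)$, and the assertion follows.
\end{proof}

Now take $f=\psi\,g(d)$ with $g(t)=\chi(t/\delta)$. Comparing the two ends of \eqref{eqtwo},
\begin{equation}\label{eqsub}
\int_\Omega\big[(qd-2\eta)f+\langle\nabla f,\nu-Z\rangle\big]\leq0 .
\end{equation}
Since $|\nu|=1$ and $|Z|\leq1$, we have $\langle\nu,\nu-Z\rangle\geq\frac12|\nu-Z|^2$. So on $\{0<d<\delta\}$, \eqref{eqgrad} and Young's inequality give
\[
\langle\nabla f,\nu-Z\rangle\geq\tfrac12\psi|g'|\,|\nu-Z|^2-g(\beta\psi+\ve)|\nu-Z|\geq-\frac{\beta^2g^2}{2|g'|}\,\psi-2\ve g .
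\]
Insert this in \eqref{eqsub}, and use \eqref{eqw} and the coarea formula. The result is
\[
\delta\int_0^1\big[\delta\,w(s)-2\eta\,\chi(s)\big]\,m(\delta s)\,ds\leq2\chi(0)\,\cE .
\]
By Assertion~\ref{ass2} and $\eta\leq\delta^2$, this implies
\[
\delta^2(I-C\delta)A\leq C\cE .
\]
We fix $\delta$ so that Assertion~\ref{ass2} applies and $C\delta\leq I/2$, and then we fix $\eta$ satisfying \eqref{eqeta}. Thus $A\leq C'e^{-\beta R}|B|$ with $C'=C'(n,\kappa)$.

By Lemma~\ref{lemdens}, $A\geq(e^{-\beta}-e^{-8\beta})\,\theta\,|B(x,1)|$. The Bishop--Gromov inequality gives
\begin{equation}\label{eqbg}
|B(x,R)|\leq(n+1)R^{n+1}e^{n\sqrt\kappa R}\,|B(x,1)| .
\end{equation}
Since $\beta>n\sqrt\kappa$, these three inequalities are incompatible when $R$ is large in terms of $n$ and $\kappa$. This proves the proposition.
\end{proof}

\section{The proof of Theorem~\ref{main}.}\label{sec4}

Let $\eta$ and $R$ be given by Proposition~\ref{key} for $\kappa=\lambda^{-2}$. Increase $R$ so that
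\begin{equation}\label{eqR}
e^{(n-\eta)(R-1)}>(n+1)R^{n+1}e^{n\sqrt\kappa R}.
\end{equation}
Set $C=(2R+1)(1+n/\eta)$, and suppose that $|H(p)|>\max\{\lambda\sqrt K,C/\rho\}$.

Apply Lemma~\ref{lempick} to $u=|H|$, with $\sigma=\eta/n$ and with $2R+1$ in place of $R$. Rescale the metric so that $|H(y)|=1$ at the resulting point $y$. Then $B(y,2R+1)$ has compact closure, and on this ball
\[
\Ric\geq-n\kappa,\qquad |H|\leq1+\eta/n .
\]
Lift the metric and the foliation to the universal cover $Y$ of this ball, and let $\widetilde y$ be a lift of $y$. All geodesics of length less than $2R+1$ issuing from $\widetilde y$ are defined, so $B(\widetilde y,2R)$ has compact closure in $Y$. Choose the unit normal $N$ on $Y$ so that $h(\widetilde y)=n$. Then $|h|\leq n+\eta$ on $Y$.

We claim that $h<n-\eta$ somewhere in $B(\widetilde y,R)$. Otherwise, the divergence theorem would give $V'\geq(n-\eta)V$ almost everywhere for $V(r)=|B(\widetilde y,r)|$, $r<R$. This contradicts \eqref{eqbg} and \eqref{eqR}.

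Hence $h$ takes every value of $(n-\eta,n)$ in $B(\widetilde y,R)$. By Sard's theorem, some point $x\in B(\widetilde y,R)$ lies on a regular leaf $L$ with $h|_L=c\in(n-\eta,n)$. The domain $\Omega(L)\cap B(x,R)$ is $(c,3n+3)$-calibrated by $N$, and $\Div N\leq n+\eta$ everywhere. This contradicts Proposition~\ref{key}, and Theorem~\ref{main} is proved. \qed

\section{The proof of the Classification Theorem~\ref{main2}.}\label{sec5}

Let $S\subset U$ and $\cF$ be as in Theorem~\ref{main2}. By (N1), $U-S$ is simply connected, so we can fix a unit normal $N$ and use Definition~\ref{defreg}.

Call a leaf \emph{spherical} if it is contained in a round sphere. If that sphere $P$ lies in $U$, then the leaf equals $P-S$. Indeed, the set of points of $P-S$ whose plaques lie in $P$ is open and closed in the connected set $P-S$. Two such spheres cannot cross, since they would meet in an $(n-1)$-sphere, which is not contained in $S$. So the open balls that they bound are nested or disjoint. Define
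\[
\cT=\text{the union of the regular leaves that are not spherical.}
\]
The main task is to prove that $|h|\leq C/\dist(\cdot,\partial U)$ on $\cT$, regardless of the position of $S$.

\subsection{Filling in the spherical leaves.}

\begin{lemma}\label{lemball}
Let $c>0$ be a regular value of $h$, and let $h(y)>c$. Assume that $B(y,5n/c)\subset U$ and that the supremum of $|h|$ on $\cT\cap B(y,5n/c)$ is less than $c$. Then the component of $\{h>c\}$ containing $y$ is $D-S$, where $D$ is an open ball of radius $n/c$. Moreover $N$ is the outer normal of $D$ along $\partial D-S$.
\end{lemma}

\begin{proof}
Suppose that $h>c$ on $B(y,r)-S$. By (N2), $c\int f\leq\int|\nabla f|$ for every Lipschitz function $f\geq0$ with compact support in $B(y,r)$, and hence $r\leq(n+1)/c$. So there is a path in $B(y,(n+2)/c)-S$ from $y$ to a first point $z$ where $h(z)=c$.

The leaf through $z$ is regular and is not in $\cT$. It is therefore $\partial D-S$, where $D$ is the ball of radius $n/c$ centered at $z-nN(z)/c$.

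Choose points $z_j\to z$ on the outer normal ray of $D$ at $z$ such that each $h(z_j)$ is a regular value. For large $j$, the leaf through $z_j$ is spherical for the same reason. It bounds the ball $D_j$ of radius $n/h(z_j)$ centered at $z_j-nN(z_j)/h(z_j)$. Since $D_j\to D$ and $z_j\notin\overline D$, the ball $D_j$ strictly contains $D$. Thus $h(z_j)<c$. As $\nabla h(z)$ is a non-zero multiple of $N(z)$, we get $N(h)<0$ at $z$. The path must then reach $z$ from inside $D$. It does not meet $\partial D$ earlier, so $y\in D$.

The component $G$ of $\{h>c\}$ through $y$ is thus contained in $D-S$. A boundary point of $G$ in $D-S$ would lie on another spherical leaf of radius $n/c$. The ball bounded by that leaf would be neither disjoint from $D$ nor nested with it, which is impossible. Since $D-S$ is connected, $G=D-S$.
\end{proof}

The lemma also applies to $-N$. It lets us replace $N$ by a field of bounded divergence.

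\begin{lemma}\label{lemcap}
Let $M>0$ be such that $M$ and $-M$ are regular values of $h$. Assume that $B(y,\rho+5n/M)\subset U$, and that the supremum of $|h|$ on the part of $\cT$ in this ball is less than $M$. Let $L\subset\cT$ be a leaf meeting $B(y,\rho)$, and put $c=h|_L$.

Then $\Omega(L)\cap B(y,\rho)$ is $(c,\frac{n+1}nM)$-calibrated by a field $Z$. Moreover $|\Div Z|\leq M$ outside a finite union of balls of radius $n/M$, each of which is contained in $\Omega(L)$ or disjoint from it.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemball}, the components of $\{|h|>M\}$ that meet $B(y,\rho)$ have the form $D_i-S$. The $D_i$ are disjoint balls of radius $n/M$, so there are finitely many. Let $a_i$ be their centers. Put $Z=N$ outside these balls, and $Z(x)=\pm\frac Mn(x-a_i)$ in $D_i$, with the sign of $h$ on $D_i-S$.

This field is continuous across $\partial D_i-S$, hence locally Lipschitz off $S$. Its divergence in $D_i$ is $\pm\frac{n+1}nM$. Since $|c|<M$, the leaf $L$ misses every $\overline{D_i}$. So $Z=N$ along $L$, and each $D_i$ lies on one side of $L$.
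\end{proof}

\subsection{An estimate for non-spherical leaves.}

In the balls of Lemma~\ref{lemcap} the divergence of $Z$ is too large for Proposition~\ref{key} to give a contradiction. The next lemma deals with this case.

\begin{lemma}\label{lemrig}
There exists $\eta_1=\eta_1(n)>0$ with the following property. If $\Omega\subset B(0,3)\subset\R^{n+1}$ is $(n,3n+3)$-calibrated, $0\in\Omega$ and $1-\eta_1\leq\dist(0,\partial\Omega)\leq1$, then $\partial\Omega$ contains a round sphere.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $\Omega_j$ with $\dist(0,\partial\Omega_j)\to1$. By Lemma~\ref{lemcal} and (M2), a subsequence converges to a $(3n+3)$-minimizer $\Omega$. It contains $B(0,1)$, and its boundary meets the unit sphere.

By (M1), every contact point is regular. Near such a point, $\partial\Omega$ is a $C^{1,\alpha}$ limit of graphs of mean curvature $n$, so it is smooth with mean curvature $n$. By the strong maximum principle, the contact set is open in the unit sphere. It is also closed, so it is the whole sphere, and $\partial\Omega$ coincides with the sphere near it.

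By (M2) again, for large $j$ the boundary $\partial\Omega_j$ contains a graph over the unit sphere. This graph is a smooth closed embedded hypersurface of constant mean curvature. It is round by Alexandrov's theorem~\cite{al}, a contradiction.
\end{proof}

\begin{lemma}\label{lemest}
There exists $C_1=C_1(n)$ such that if $p\in\cT$, $B(p,\rho)\subset U$, and $h$ is bounded on $\cT\cap B(p,\rho)$, then $|h(p)|\leq C_1/\rho$.
\end{lemma}

\begin{proof}
Let $\eta\leq\eta_1$ and $R$ be given by Proposition~\ref{key} with $\kappa=0$. Suppose that $|h(p)|\rho>n(2R+10)(1+2n/\eta)$. Apply Lemma~\ref{lempick} to $|H|$ on $\cT$, with $\sigma=\eta/(2n)$. After rescaling, and possibly reversing $N$, we get a point $y\in\cT$ with
\[
h(y)=n,\qquad B(y,2R+10)\subset U,\qquad |h|\leq n+\eta/2\ \text{ on }\cT\cap B(y,2R+10).
\]
Let $L$ be the leaf through $y$ and let $\Omega=\Omega(L)$. Choose $M\in(n+\eta/2,n+\eta)$ with $\pm M$ regular values of $h$. By Lemma~\ref{lemcap}, $\Omega\cap B(y,2R+5)$ is $(n,3n+3)$-calibrated by a field $Z$.

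By Proposition~\ref{key}, $\Div Z>M$ on a subset of $\Omega\cap B(y,R)$ of positive volume. So one of the balls of Lemma~\ref{lemcap} is contained in $\Omega$ and meets $B(y,R)$. Its center $a$ lies in $B(y,R+1)$, and
\[
\dist(a,\partial\Omega)\geq n/M\geq1-\eta_1 .
\]
A point of $\partial\Omega$ nearest to $a$ lies in $B(y,2R+2)$. There $\partial\Omega$ is smooth with mean curvature $n$, by (M1) and Lemma~\ref{lemcal}. Comparison with the touching ball gives $\dist(a,\partial\Omega)\leq1$.

By Lemma~\ref{lemrig}, $\partial\Omega$ contains a round sphere $P$. Then $P-S$ is non-empty, open and closed in $L$. So $L$ is spherical, contrary to $y\in\cT$.
\end{proof}

\subsection{Removing the boundedness assumption.}

We will use the following form of Alexandrov's theorem, due to Delgadino and Maggi~\cite{dm}. \emph{A set of finite perimeter and finite positive volume in $\R^{n+1}$ whose reduced boundary has constant distributional mean curvature is, up to a null set, a finite union of disjoint open balls of equal radii.} As in~\cite{mpr2}, Baire's theorem will reduce the problem to a well-behaved piece of the singular set.

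\begin{lemma}\label{lembdd}
Every point of $U$ has a neighborhood in which $h|_\cT$ is bounded.
\end{lemma}

\begin{proof}
Let $S'\subset S$ be the relatively closed set of points where this fails, and suppose that $S'\neq\emptyset$. By Baire's theorem and the smallness of $S$, there are $z\in S'$, $r>0$ and $s<n-1$ such that $B(z,3r)\subset U$ and the compact set $Q=S'\cap\overline{B(z,2r)}$ can be covered by $O(\tau^{-s})$ balls of radius $\tau$ as $\tau\to0$.

Since $S$ is closed and totally disconnected, $z$ has an open neighborhood $G\subset B(z,r)$ with $\partial G\cap S=\emptyset$. Let $M_0=\max_{\partial G}|h|$. As $z\in S'$, some leaf $L\subset\cT$ meets $G$ and has $|c|>M_0$, where $c=h|_L$. This leaf cannot meet $\partial G$, so $L\subset G$. We will show that $L$ is spherical, which is a contradiction.

Let $y\in L$ and $t=\dist(y,Q)$. Then $t<r$ and $t=\dist(y,S')$. For $y'\in\cT\cap B(y,t/2)$, the closed ball of radius $t/4$ about $y'$ is a compact subset of $U-S'$. So Lemma~\ref{lemest} applies, and gives $|h(y')|\leq4C_1/t$.

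Put $C_2=4C_1+20n$, and choose $M\in(C_2/t,2C_2/t)$ with $\pm M$ regular values. By Lemma~\ref{lemcap}, $\Omega(L)\cap B(y,t/4)$ is $(c,3C_2/t)$-calibrated. Item 2 of Lemma~\ref{lemcal} then has two consequences. The first is
\begin{equation}\label{eqarea}
\cH^n(L\cap B(y,t/10))\leq C(n)\,t^n .
\end{equation}
The second is that
\begin{equation}\label{eqvar2}
\int_L\Div_LW=c\int_L\langle W,N\rangle
\end{equation}
for fields $W$ with compact support in $B(y,t/4)$. These balls cover $\overline L-Q$. By a partition of unity, \eqref{eqvar2} holds for every Lipschitz field with compact support in $\R^{n+1}-Q$.

The set $L_\tau=L\cap\{\tau/2<\dist(\cdot,Q)\leq\tau\}$ is covered by $O(\tau^{-s})$ balls of radius $\tau/20$ centered in $L_\tau$. By \eqref{eqarea},
\[
\cH^n(L_\tau)=O(\tau^{n-s})=o(\tau).
\]
Summing over dyadic values of $\tau$ shows that $L$ has finite area. Let $\zeta_\tau$ vanish where $\dist(\cdot,Q)\leq\tau/2$, equal $1$ where $\dist(\cdot,Q)\geq\tau$, and satisfy $|\nabla\zeta_\tau|\leq2/\tau$. Then $\int_L|\nabla\zeta_\tau|\to0$. Applying \eqref{eqvar2} to $\zeta_\tau W$, we conclude that \eqref{eqvar2} holds for every $W\in C^1_c(\R^{n+1})$.

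One of the two components of $(U-S)-L$ contains the connected set $U-(S\cup\overline{B(z,r)})$. The other component $E$ is bounded. Its boundary lies in $L\cup S$, so $E$ has finite perimeter, and its reduced boundary agrees with $L$ up to an $\cH^n$-null set. By \eqref{eqvar2} and the theorem of Delgadino and Maggi, $L$ lies in a finite union of spheres which bound disjoint balls. These spheres meet in finitely many points, and such points do not disconnect $L$ since $n\geq2$. Hence $L$ lies in a single sphere, as claimed.
\end{proof}

Lemmas~\ref{lemest} and~\ref{lembdd} together give
\begin{equation}\label{eqT}
|h(p)|\leq C_1/\rho\qquad\text{whenever }p\in\cT\text{ and }B(p,\rho)\subset U .
\end{equation}

\subsection{Completing the proof.}

We begin with item 1, for which we must also treat leaves that are not regular. Suppose that $B(y,\rho)\subset U$ and, after choosing the sign of $N$, that
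\[
c_0:=h(y)>(4C_1+24n)/\rho .
\]
By \eqref{eqT}, $|h|\leq2C_1/\rho<c_0/2$ on $\cT\cap B(y,\rho/2)$. Hence Lemma~\ref{lemball} applies at every point $y'\notin S$ with $|y'-y|\leq2n/c_0$, for every regular value $c\in(c_0/2,h(y'))$.

First apply it at $y$, with regular values $c$ increasing to $c_0$. The resulting balls $D_c$ decrease to an open ball $D$ of radius $n/c_0$, in the sense that $\bigcap\overline{D_c}=\overline D$. We have $y\in\overline D$ and $h\geq c_0$ on $D-S$. By continuity, $N$ is the outer normal along $\partial D-S$, so $\partial D-S$ is a leaf.

If $h$ were identically $c_0$ on $D-S$, the divergence theorem and (N2) would give $\cH^n(\partial D)=c_0|D|$. But $\cH^n(\partial D)=\frac{n+1}nc_0|D|$. So $h(y')>c_0$ for some $y'\in D-S$.

Now apply Lemma~\ref{lemball} at $y'$, with regular values $c$ decreasing to $c_0$. The resulting balls increase, they are contained in $D$, and their radii tend to $n/c_0$. They therefore exhaust $D$, and $h>c_0$ on $D-S$. It follows that $y\in\partial D$, which proves item 1.

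Next let $U=\R^{n+1}$. By item 1 every non-minimal leaf is spherical, and by \eqref{eqT}, $h=0$ on $\cT$. Fix $y$ with $h(y)\neq0$, say $h(y)>0$. As the regular value $c$ decreases to $0$, the balls $D_c\ni y$ of Lemma~\ref{lemball} increase and their radii tend to infinity. Their union $\Pi$ is thus $\R^{n+1}$ or an open half-space, and $\Pi-S$ is the component of $\{h\neq0\}$ containing $y$. No three open half-spaces are pairwise disjoint, so there are at most two such components.

The ball bounded by the leaf through $x\in\Pi-S$ depends continuously on $x$. The condition that it meet a given ball of this family is open in $x$. It is equivalent to the condition that the two balls be nested, which is closed. Hence all these balls are nested, and item 2 is proved.

Finally, suppose that $\cF$ is not minimal and has a properly embedded minimal leaf $L$. Then each $\Pi$ above is a half-space. By continuity and connectedness, $N$ is a constant normal vector along $\partial\Pi-S$. Replace $N$ by this constant in each $\Pi$. The new field is locally Lipschitz off $S$, is divergence free, and equals $N$ along $L$. So $\Omega(L)$ is $(0,0)$-calibrated in every ball, and it minimizes perimeter by Lemma~\ref{lemcal}. Its boundary $\overline L$ misses an open half-space, so it is a hyperplane by (M1). This proves item 3 and finishes the proof of Theorem~\ref{main2}. \qed

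\end{document}
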